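# Conformal dimension of the Julia sets of real McMullen maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Julia sets $J_\lambda$ of the maps $f_\lambda(z)=z^2+\lambda/z^2$ for $-(3+2\sqrt2)/16\le\lambda<0$. We prove that the conformal dimension of $J_\lambda$ depends continuously on $\lambda$, equals $1$ at the left end of this interval and tends to $2$ at the right end. It follows that every $s\in(1,2)$ is the conformal dimension of a Sierpiński carpet Julia set of degree four. In particular, the set of conformal dimensions of Julia sets of rational maps is exactly $\{0\}\cup[1,2]$.

## 1. Introduction

A homeomorphism $\phi$ between metric spaces is *quasisymmetric* if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,a)\le r\,d(x,b)$ implies $d(\phi(x),\phi(a))\le\eta(r)\,d(\phi(x),\phi(b))$. The *conformal dimension* $\dim_C X$ is the infimum of the Hausdorff dimensions of the quasisymmetric images of $X$. If only Ahlfors regular images are allowed, one obtains the *Ahlfors regular conformal dimension* $\dim_{AR}X\ge\dim_CX$. A *Sierpiński carpet* is a connected, locally connected, nowhere dense compact subset of $\widehat{\mathbb C}$ whose complementary components are bounded by pairwise disjoint Jordan curves.

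This article solves the following realization problem: *which numbers are conformal dimensions of Julia sets of rational maps?* By a theorem of Kovalev [Kov06], no metric space has conformal dimension in $(0,1)$. Cheeger and Eriksson-Bique [CE23] constructed planar carpets of every conformal dimension in $(1,2)$, but these do not come from dynamics. Fu and Yang [FY20] proved that every number in $(1,2)$ is the *Hausdorff* dimension of a carpet Julia set. They deform within hyperbolic components, where the conformal dimension does not change.

Much less is known about the conformal dimension of Julia sets. Haïssinsky and Pilgrim [HP12] computed it for Cantor sets of circles, and constructed carpets of growing degree whose conformal dimensions tend to $2$. Park [Par22] characterized the hyperbolic critically finite maps with conformal dimension $1$. The closest result to ours is due to Pilgrim and Thurston [PT21, Theorem E]. In the family
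$$f_\lambda(z)=z^2+\lambda/z^2$$
they found two sequences of hyperbolic carpets whose conformal dimensions tend to $1$ and to $2$.

Hyperbolic maps give only countably many values. To our knowledge, it was not known whether uncountably many values occur, or whether the values in a fixed degree are dense in any interval.

Let $J_\lambda$ be the Julia set of $f_\lambda$ and put $\lambda_*=-(3+2\sqrt2)/16$. The critical points other than $0$ and $\infty$ are called *free*.

**Theorem 1.1.** *For every $\lambda\in[\lambda_*,0)$ we have $\dim_CJ_\lambda=\dim_{AR}J_\lambda$. This common value $D(\lambda)$ has the following properties.*

*(a) $D$ is continuous on $[\lambda_*,0)$.*

*(b) $D(\lambda_*)=1$, and $D(\lambda)\to2$ as $\lambda\to0$.*

*(c) The free critical points escape to $\infty$ for an open dense set of parameters, and $D$ is constant on each component of this set.*

Thus the graph of $D$ is a devil's staircase. We do not prove that $D$ is monotone. The intermediate value theorem leads to our main result.

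**Theorem 1.2.** *For every $s\in(1,2)$ there is $\lambda\in(\lambda_*,0)$ such that $J_\lambda$ is a Sierpiński carpet and $\dim_CJ_\lambda=\dim_{AR}J_\lambda=s$.*

As a consequence, we have

**Corollary 1.3.** *A number is the conformal dimension of the Julia set of a rational map if and only if it belongs to $\{0\}\cup[1,2]$. All these numbers occur in degree four.*

The starting point is an idea of Qiu, Yang and Yin [QYY18]. For McMullen maps with positive parameter, they observed that the critical orbit is trapped in a line. Koebe's theorem then controls all pullbacks uniformly, whether or not the map is hyperbolic. They used this to uniformize carpets by round ones. We apply it to negative parameters and cut $J_\lambda$ into uniformly quasisymmetric copies of one piece. The Cantor circles studied in [HP12, QYY18] give the limit $2$.

The conformal dimension then becomes a critical exponent of combinatorial moduli. The folding and submultiplicativity arguments follow Bourdon and Kleiner [BK13], and the passage to $\dim_{AR}$ uses a theorem of Carrasco Piaggio [Car13]. The equality $\dim_C=\dim_{AR}$ is known for quasiself-similar spaces [Eri24], and upper semicontinuity is known in a related setting [Cav23].

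The main difficulty is lower semicontinuity. Our carpets have no rotational symmetry exchanging the radial and angular directions, and their Fatou components may almost touch at infinitely many scales. Lemma 4.2 deals with the first problem and Proposition 3.4 with the second.

In §2 we describe the tiles and their geometry. In §3 we identify the conformal dimension with a critical exponent. In §4 we prove that this exponent is continuous. In §5 we determine its range and prove the results above.

## 2. Preliminaries and the geometry of tiles

### 2.1. Folding

Write $\lambda=-t^4$ with $t>0$. Then $f_\lambda$ is linearly conjugate to
$$f(z)=t(z^2-z^{-2}),$$
whose Julia set we denote by $J$. The free critical points satisfy $z^4=-1$, and their values are $\pm v$, where $v=2it$.

There is a unique fixed point $\beta>1$, given by $t=\beta^3/(\beta^4-1)$. The interval $[\lambda_*,0)$ corresponds to $0<t\le t_*=\frac12\sqrt{1+\sqrt2}$. In this range
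$$1/\beta<t<2t\le\beta,$$
and $2t=\beta$ only for $t=t_*$. Points with $|z|>\beta$ or $|z|<1/\beta$ escape to $\infty$.

Let $\Omega$ be the closed first quadrant, including $\infty$. Put $\pi(x+iy)=|x|+i|y|$ and $F=\pi\circ f:\Omega\to\Omega$. Then $\pi\circ f^n=F^n\circ\pi$. The maps
$$\sigma(z)=i\bar z,\qquad \tau(z)=1/\bar z,\qquad \kappa=\sigma\circ\tau$$
generate a group $\mathcal A=\{1,\tau,\sigma,\kappa\}$ of spherical isometries of $\Omega$ under which $F$ is invariant. The map $f$ sends the fundamental domain $\{|z|\ge1,\ 0\le\arg z\le\pi/4\}$ homeomorphically onto $\Omega$. Let $h$ be its inverse and put $h_a=a\circ h$ for $a\in\mathcal A$. An element $a\ne1$ fixes $h(y)$ exactly when $y\in I(a)$, where
$$I(\sigma)=i[2t,\infty],\qquad I(\tau)=i[0,2t],\qquad I(\kappa)=\{v\}.$$

We regard $\mathcal A$ as an alphabet. Juxtaposition always means concatenation of words. For $w=a_1\cdots a_n$ put $h_w=h_{a_1}\circ\cdots\circ h_{a_n}$. We call $1,\tau$ the *real letters* and $\sigma,\kappa$ the *imaginary letters*. Let
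$$N=\Omega\cap\{1/(2\beta)\le|z|\le2\beta\},\qquad X=\bigcap_{n}\bigcup_{w\in\mathcal A^n}h_w(N),\qquad X_w=h_w(X).$$
We have $h_a(N)\subset N$, and $X$ is the set of non-escaping points of $\Omega$.

**Lemma 2.1.** *Let $y,y'\in N$ and let $w,w'$ be distinct words of the same length.*

*(a) The point $h_w(y)$ is real if and only if $y$ and all letters of $w$ are real. It is imaginary if and only if $y$ is real and $w$ is an imaginary letter followed by real letters.*

*(b) We have $h_w(y)=h_{w'}(y')$ if and only if $y=y'$, $w=uaw_1$, $w'=ua'w_1$ and $h_{w_1}(y)\in I(a\circ a')$. In this case either $y$ is imaginary and $w_1$ is empty, or $y$ is real and $w_1$ is an imaginary letter followed by real letters.*

*Proof.* The point $h(y)$ lies on an axis only when $y$ is real, and then $h(y)>1$. This gives (a). It also shows that a point on an axis lies in at most one set $h_w(N)$ of each length.

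For (b), applying $F^{|w|}$ gives $y=y'$. Write $w=uaw_1$ and $w'=ua'w_1'$ with $a\ne a'$. The equality holds exactly when $h_{w_1}(y)=h_{w_1'}(y)\in I(a\circ a')$. This point is imaginary, so $w_1=w_1'$. $\square$

Put $\Lambda=X\cap\mathbb R$. Then $X\cap i\mathbb R=i\Lambda$ and $\Lambda=h(\Lambda)\sqcup\tau h(\Lambda)$. The extreme points of $\Lambda$ are $1/\beta$ and $\beta$. The sets $h_w(\Lambda)$, where $w$ is a real word, are called *cylinders*. Cylinders of the same length have disjoint convex hulls, and by the next lemma $\Lambda$ is a Cantor set. The four *corners of depth $k\ge1$* are
$$\Lambda_a^k=a(h^k(\Lambda))=h_{a1^{k-1}}(\Lambda),\qquad a\in\mathcal A.$$
They are the end pieces of $\Lambda$ and $i\Lambda$ containing the points $a(\beta)$.

### 2.2. Uniform geometry of the pullbacks

In this subsection constants may depend on $t$, and $\operatorname{dist}$ and $\operatorname{diam}$ are spherical.

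**Lemma 2.2.** *The maps $h_w:N\to N$ are uniformly quasisymmetric, and $\operatorname{diam}h_w(N)\to0$ as $|w|\to\infty$. Moreover, $X=J\cap\Omega$, and $X$ and $J$ are connected and locally connected.*

*Proof.* Each $h_a$ is quasisymmetric on $N$, because it is locally bi-Lipschitz except at $v$, where it behaves like a square root on a half-disk. By Koebe's theorem, the conformal and anticonformal maps of a fixed domain into $\mathbb C$ are uniformly quasisymmetric on each fixed compact subset.

Write $w=uabw_2$, where $w_2$ is the longest real suffix and $a,b$ are letters. Some factors may be absent. By reflection, $h_1$ and $h_\tau$ extend to univalent or anti-univalent self-maps of the right half-plane. The last letter of $w_2$ maps $N$ into a fixed compact subset of that half-plane, so Koebe's theorem applies to the rest of $w_2$. Since $b$ is imaginary, $h_{ab}(N)$ lies in a fixed compact subset of the interior of $\Omega$. On this interior $h_u$ is conformal or anticonformal, so Koebe's theorem applies again. Thus $h_w$ is a composition of at most five uniformly quasisymmetric maps.

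Choose a disk $\Delta$ in the interior of $N$ with $F(\Delta)\subset\{|z|>2\beta\}$. The sets $h_w(\Delta)$, over all words $w$, are pairwise disjoint. Each contains a disk of radius comparable to $\operatorname{diam}h_w(N)$. Hence these diameters tend to zero. Every point of $X$ is therefore a limit of escaping points, and $X=J\cap\Omega$.

The set $\bigcup_{|w|=n}h_w(N)$ contains $i\beta\in I(\sigma)$ and $i/\beta\in I(\tau)$. By induction it is connected for all $n$. So $X$ and $J$ are connected. They are finite unions of continua of arbitrarily small diameter, hence locally connected. $\square$

The *tiles of level $n$* are the sets $\gamma(X_w)$, where $|w|=n$ and $\gamma\in\{\pm z,\pm\bar z\}$. They cover $J$. By Lemma 2.1, $X_w$ meets at most six other sets $X_{w'}$ of the same level.

**Lemma 2.3.** *There are $c>0$ and $n_0\ge1$ with the following properties.*

*(a) $\operatorname{diam}X_{wa}\ge c\operatorname{diam}X_w$ for every letter $a$, and $\operatorname{diam}X_{wu}\le\frac12\operatorname{diam}X_w$ if $|u|=n_0$.*

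*(b) If two tiles $Y,Y'$ of the same level meet, then $\operatorname{diam}Y'\ge c\operatorname{diam}Y$.*

*(c) If they do not meet, then $\operatorname{dist}(Y,Y')\ge c\operatorname{diam}Y$.*

*Proof.* Part (a) follows from Lemma 2.2. For (b), apply $\pi$ and Lemma 2.1. The two tiles become equal, or become the images under $h_u$ of two isometric sets $X_{aw_1}$, $X_{a'w_1}$ that meet. Now use Lemma 2.2.

We prove (c). Choose $\delta'>0$ so that the $\delta'$-neighborhood of $X$ in $\Omega$ lies in $N$. If $v\notin X$, we also require that it avoid the $F$-orbit of $v$. By compactness there is $\delta\in(0,\delta')$ with the following property. For $z\in X$, the set $\Delta=\Omega\cap B(z,\delta)$ is connected and meets at most one axis. If it meets an axis, the intersection lies in a segment $I$ of that axis which meets $X$ and stays within $\delta'$ of $X$.

We may assume that $Y=X_w$, with $|w|=n$. Let $x=h_w(z)\in Y$. The open set $(\pi\circ f^n)^{-1}(\Delta)$ is the union of the pieces $\gamma h_{w'}(\Delta)$, one for each tile of level $n$. Let $U$ be its component containing $x$. By Lemma 2.1, there are three possibilities:

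1. $U=h_w(\Delta)$;
2. $U$ is the union of $h_w(\Delta)$ and its mirror image in an axis;
3. $w=uaw_1$, the segment $h_{w_1}(I)$ is imaginary, and $U$ is a union of pieces $h_{ua'w_1}(\Delta)$.

The tiles belonging to the pieces of $U$ have a common point. In case 2, and in case 3 with $v\notin h_{w_1}(I)$, there are two pieces, and their tiles share $h_w(y)$ for any $y\in I\cap X$. If $v=h_{w_1}(y)$ with $y\in I$, then $y$ lies in the orbit of $v$. Hence $y\in X$, and all four tiles contain $h_w(y)$. It follows that every tile of level $n$ that meets $U$ also meets $Y$.

It remains to bound $\operatorname{dist}(x,\partial U)$ from below. In case 3, a point of $\partial U$ has the form $h_{ua'w_1}(y)$ with $\operatorname{dist}(y,z)=\delta$. Reflecting two points into the same fundamental domain does not increase their distance. Therefore
$$\operatorname{dist}\big(h_{a'w_1}(y),h_{aw_1}(z)\big)\ge\operatorname{dist}\big(h_{aw_1}(y),h_{aw_1}(z)\big)\ge c'\operatorname{diam}X_{aw_1}.$$
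Applying the quasisymmetric map $h_u$ gives $\operatorname{dist}(x,\partial U)\ge c\operatorname{diam}X_w$. In cases 1 and 2 the same estimate applies directly to $h_w$. $\square$

Lemma 2.3 says that the tiles form a quasi-visual approximation in the sense of [BM22]. We recall the resulting metric. For $x\ne y$ in $J$, let $\nu(x,y)$ be the largest $n$ such that $x$ and $y$ lie in tiles of level $n$ that meet. Put $\nu(x,y)=0$ if there is no such $n$. By Lemma 2.3,
$$\operatorname{dist}(x,y)\asymp\operatorname{diam}Y\quad\text{for every tile }Y\ni x\text{ of level }\nu(x,y).\tag{2.1}$$

The triangle inequality and Lemma 2.3(a) give $\nu(x,y)\ge\min\{\nu(x,z),\nu(z,y)\}-C$. By [Hei01, Proposition 14.5], there are $\xi\in(0,1)$ and a metric $d\asymp\xi^{\nu}$ on $J$. By (2.1) and Lemma 2.3, it has the following properties.

- The identity map from the spherical metric to $d$ is quasisymmetric.
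- Tiles of level $n$ have $d$-diameter comparable to $\xi^n$, and disjoint ones are at $d$-distance at least $c\xi^n$.
- A $d$-ball of radius $A\xi^n$ meets at most $C(A)$ tiles of level $n$. In particular, $d$ is doubling.

## 3. Combinatorial modulus and conformal dimension

### 3.1. Spanning sets

Let $G_n$ be the graph on $\mathcal A^n$ in which distinct words $w,w'$ are adjacent when $X_w\cap X_{w'}\ne\emptyset$. For $Z\subset\mathcal A^n$ put $X_Z=\bigcup_{w\in Z}X_w$. Then $Z$ is connected in $G_n$ exactly when $X_Z$ is connected. We say that $Z$ *meets* a set if $X_Z$ does.

A continuum in $X$, or a connected set of words, is *spanning* if it meets both $\Lambda$ and $i\Lambda$. For $p>1$, define
$$M_p(n)=\min\Big\{\sum_{w\in\mathcal A^n}\rho(w)^p:\ \rho\ge0,\ \sum_{w\in Z}\rho(w)\ge1\text{ for every spanning }Z\subset\mathcal A^n\Big\}.$$
A weight $\rho$ satisfying the constraint is *admissible*. We call $\sum\rho^p$ its *mass* and $\sum_{Z}\rho$ the *length* of $Z$. The same definition gives the *modulus* of any family of sets of words, and modulus is subadditive over families. We write $M_p^*(n)=\max_{j\le n}M_p(j)$.

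A set $Z\subset\mathcal A^{m+n}$ has a set of *prefixes* in $\mathcal A^m$, and a *fold* in $\mathcal A^n$ obtained by deleting the first $m$ letters. Both are connected if $Z$ is connected. The prefixes of a spanning set form a spanning set.

**Lemma 3.1.** *(a) A spanning subset of $\mathcal A^n$ has at least $2^n$ elements.*

*(b) If a connected set $Z\subset\mathcal A^{m+n}$ has at least five prefixes in $\mathcal A^m$, then its fold is spanning.*

*Proof.* (a) Take a path in the set from a word meeting $\Lambda$ to a word meeting $i\Lambda$. Consider its longest initial part whose words begin with real letters, and its longest final part whose words begin with imaginary letters. They are disjoint. After the first letter is deleted, each is spanning by Lemma 2.1. Now use induction.

(b) An edge of $Z$ between different prefixes $u,u'$ gives a point $y$ of the fold with $h_u(y)=h_{u'}(y)$. If $y\in i\Lambda$, then $u,u'$ differ only in their last letter. If $y\in\Lambda$, they differ only in the letter preceding their last imaginary letter. Edges of one of these two kinds connect at most four prefixes. So both kinds occur. $\square$

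**Lemma 3.2.** *There is an absolute constant $b$ such that, for all $t$, all $m\ge3$ and all $n\ge0$,*
$$M_p(m+n)\le b^pM_p(m)M_p(n).$$

*Proof.* Let $\rho_m,\rho_n$ be optimal weights. Let $\hat\rho(u)$ be the sum of $\rho_m$ over the ball of radius $4$ about $u$ in $G_m$, and let $b$ bound the size of such balls. The weight $\rho(uw)=\hat\rho(u)\rho_n(w)$ has mass at most $b^pM_p(m)M_p(n)$.

Let $Z$ be spanning and let $u$ be one of its prefixes. Since $Z$ has at least eight prefixes, we can grow a connected subset of $Z$, one word at a time, until it has exactly five prefixes, including $u$. These lie within distance $4$ of $u$. By Lemma 3.1(b), the sum of $\rho_n(w)$ over the words $u'w$ of this subset is at least $1$. Multiply by $\rho_m(u)$ and sum over $u$. This shows that $\rho$ is admissible. $\square$

Define the *critical exponent*
$$Q(t)=\inf\{p>1:M_p(n)\to0\text{ as }n\to\infty\}.$$
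The constant weight $2^{-n}$ shows that $Q(t)\le2$. Optimal weights are at most $1$, so $M_p(n)$ is non-increasing in $p$. Together with Lemma 3.2, this gives
$$M_p(n)\to0\ \text{ if }p>Q(t),\qquad M_p(n)\ge b^{-p}\ \text{ if }1<p<Q(t)\text{ and }n\ge3.\tag{3.1}$$

### 3.2. Narrow passages

For the rest of §3 we fix $t$, and constants may depend on $t$ and $p$. Balls are taken in the metric $d$. We first record a logarithmic cutoff.

**Lemma 3.3.** *Let $x\in X$ and $0<2s\le s'$. For all large $n$, there is a weight on $\mathcal A^n$, supported on tiles contained in $B(x,s')$, with mass at most*
$$C\big(\log(s'/s)\big)^{1-p}M_p^*(n),$$
*which gives length at least $1$ to every connected set meeting both $\overline B(x,s)$ and $X\setminus B(x,s')$. The constant $C$ is independent of $x,s,s',n$.*

*Proof.* First let $s'=2s$. Let $j\ge0$ be the least integer with $\xi^j\le c_1s$, where $c_1$ is a small constant. For each $u\in\mathcal A^j$ with $X_u$ contained in the annulus $\{s<d(x,\cdot)<2s\}$, put $\rho(uw)=\rho_{n-j}(w)$, where $\rho_{n-j}$ is optimal. Put $\rho=0$ elsewhere. The number of such $u$ is bounded, so the mass is at most $CM_p^*(n)$.

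A connected set crossing the annulus contains a word whose tile meets $\{d(x,\cdot)=3s/2\}$. Starting from this word, grow a connected subset with exactly five prefixes of length $j$. If $c_1$ is small, their tiles lie in the annulus. Lemma 3.1(b) shows that the length is at least $1$.

In general, average these weights over $\lfloor\log_2(s'/s)\rfloor$ disjoint annuli. $\square$

The graph $G_m$ does not record how narrow the contact between two tiles is. We therefore give its edges resistances. Consider an edge $e=\{w,w'\}=\{uaw_1,ua'w_1\}$ with $a\circ a'\in\{\sigma,\tau\}$, and put $H=I(a\circ a')\setminus\{v\}$. We call $e$ *open* if
$$h_{w_1}(\Lambda_c^\ell)\subset H\quad\text{for some }c\in\mathcal A\text{ and some }\ell\ge1.\tag{3.2}$$
The least such $\ell$ is denoted by $\ell(e)$. Edges with $a\circ a'=\kappa$ are not open.

By Lemma 2.1, $X_w\cap X_{w'}$ is the image under $h_w$ of $\{y\in X:h_{w_1}(y)\in I(a\circ a')\}$. For $a\circ a'\in\{\sigma,\tau\}$ this set is an end segment of $\Lambda$ or of $i\Lambda$, since $h_{w_1}$ is strictly monotone there. We obtain three facts.

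- If $e$ is not open, then $X_w\cap X_{w'}$ is a single point.
- If $e$ is open, then $h_w=h_{w'}$ on a corner of depth $\ell(e)$.
- If $e$ is open, then $X_w\cap X_{w'}$ has $d$-diameter at most $C\xi^{m+\ell(e)}$. Indeed, when $\ell(e)\ge2$, minimality shows that the end segment lies in a corner of depth $\ell(e)-1$.

For $m\ge1$, an *open path* is a simple path of open edges in $G_m$ from a word meeting $\Lambda$ to a word meeting $i\Lambda$. Define
$$K_p(m)=\min\Big\{\sum_{e\text{ open}}\ell(e)^{1-p}\rho(e)^p:\ \rho\ge0,\ \sum_{e\in P}\rho(e)\ge1\text{ for every open path }P\Big\}.$$
Giving each edge the sum of the weights of its two ends shows that $K_p(m)\le C M_p(m)$.

**Proposition 3.4.** *If $1<p<Q(t)$, then $K_p(m)\to\infty$ as $m\to\infty$. In particular, $M_p(m)\to\infty$.*

*Proof.* Fix $p<p'<Q(t)$. There are $c_0>0$ and arbitrarily large $n$ with
$$M_{p'}(n)\ge c_0M_{p'}^*(n).\tag{3.3}$$
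If $M_{p'}$ is unbounded, take the times at which it reaches a new maximum. If it is bounded, use (3.1).

Suppose that $K_p(m)\le K$ for infinitely many $m$. Take such an $m$, large, and an optimal edge weight $\rho$. Fix $\varepsilon>0$. Call an open edge *bad* if $\rho(e)>\varepsilon\ell(e)$, and *good* otherwise. Since $\sum\ell(e)(\rho(e)/\ell(e))^p\le K$, there are at most $K\varepsilon^{-p}$ bad edges, and
$$\sum_{e\text{ good}}\ell(e)^{1-p'}\rho(e)^{p'}\le K\varepsilon^{p'-p}.\tag{3.4}$$

No spanning set lies in a ball of radius $s_0=d(\Lambda,i\Lambda)/2$. We divide the spanning subsets of $\mathcal A^n$ into three families and bound their $p'$-moduli for large $n$. The constants $C$ below are independent of $m$, $n$ and $\varepsilon$.

*Sets meeting a tile at the end of a bad edge.* By Lemma 3.3 with $s=C\xi^m$ and $s'=s_0$, their modulus is at most $CK\varepsilon^{-p}m^{1-p'}M_{p'}^*(n)$.

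*Sets meeting the contact point of a non-open edge of $G_m$.* There are finitely many such points. Lemma 3.3 with arbitrarily small $s$ shows that the modulus is $o(M_{p'}^*(n))$ as $n\to\infty$.

*The remaining sets.* For each such set $Z$ there is an open path $P$ of good edges such that $Z$ meets $X_w\cap X_{w'}$ for every $\{w,w'\}\in P$. For a good edge $e$, let $\psi_e$ be the weight of Lemma 3.3, centered at a point of this intersection, with $s=C\xi^{m+\ell(e)}$ and $s'=2C\xi^m<s_0$. Its mass is at most $C\ell(e)^{1-p'}M_{p'}^*(n)$. The weight $\sum_{e\text{ good}}\rho(e)\psi_e$ gives length at least $1$ to $Z$. The supports of the $\psi_e$ have bounded overlap. By (3.4), the modulus of this family is at most $CK\varepsilon^{p'-p}M_{p'}^*(n)$.

Add the three bounds and let $n\to\infty$ along (3.3). We get
$$c_0\le CK\varepsilon^{-p}m^{1-p'}+CK\varepsilon^{p'-p}.$$
Letting $m\to\infty$ and then $\varepsilon\to0$ gives a contradiction. $\square$

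### 3.3. The critical exponent is the conformal dimension

We use the following consequence of Carrasco Piaggio's characterization of $\dim_{AR}$, which was also found by Keith and Kleiner.

**Theorem 3.5** ([Car13, Theorem 1.3]). *Let $Y$ be a compact, connected, doubling metric space and let $p>1$. Suppose that for every $L\ge1$ and $\varepsilon>0$, the following holds for all small $\delta>0$. For every $x\in Y$, every $r\le\operatorname{diam}Y$ and every maximal $\delta r$-separated set $V\subset Y$, there is $\rho:V\to[0,\infty)$ such that:*

- *$\sum\rho^p<\varepsilon$;*
- *the sum of $\rho$ is at least $1$ over every chain in $V$ that starts in $B(x,2r)$, has steps at most $L\delta r$, and has diameter at least $r/2$.*

*Then $\dim_{AR}Y\le p$.*

**Theorem 3.6.** *For $0<t\le t_*$, we have $\dim_CJ=\dim_{AR}J=Q(t)$.*

*Proof.* Let $p>Q(t)$. We apply Theorem 3.5 to $(J,d)$. Let $n$ be the largest level at which disjoint tiles are guaranteed to be more than $L\delta r$ apart, so that $\xi^n\asymp L\delta r$. Let $j$ be the least integer with $\xi^j\le c_1r$, where $c_1$ is small. Assign to each $y\in V$ a tile $\gamma(X_{uw})\ni y$ of level $n$, with $|u|=j$. Put $\rho(y)=\rho_{n-j}(w)$ if $y\in B(x,3r)$, where $\rho_{n-j}$ is optimal, and put $\rho(y)=0$ otherwise.

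Follow a chain until its diameter first reaches $r/2$. This part stays in $B(x,3r)$, and its consecutive tiles meet. They lie in more than sixteen tiles of level $j$. So their words form a connected set with at least five prefixes, and Lemma 3.1(b) gives length at least $1$. The mass is at most $C(L)M_p(n-j)$, which tends to zero uniformly as $\delta\to0$. Hence $\dim_{AR}J\le Q(t)$.

Since $J$ is connected, $\dim_CJ\ge1$. Now let $1<p<Q(t)$, and let $\phi$ be a quasisymmetric map of $J$ onto a metric space. Put $r(u)=\operatorname{diam}\phi(X_u)$. The maps $\phi\circ h_u$ are uniformly quasisymmetric on $X$. So every spanning $Z\subset\mathcal A^n$ satisfies
$$\sum_{w\in Z}r(uw)\ge\operatorname{diam}\phi(h_u(X_Z))\ge c\,r(u),$$
with $c$ independent of $u$, $n$ and $Z$. By Proposition 3.4, we can fix $n$ such that
$$\sum_{w\in\mathcal A^n}r(uw)^p\ge c^pM_p(n)\,r(u)^p\ge r(u)^p\quad\text{for all }u.$$

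Distribute unit mass on $\mathcal A^{\mathbb N}$ in blocks of $n$ letters, dividing the mass of $u$ in proportion to the numbers $r(uw)^p$. Each word $u$ whose length is a multiple of $n$ receives mass at most $Cr(u)^p$. Let $\mu$ be the image of this measure on $X$. It has no atoms.

Let $E\subset X$ be a closed set with at least two points, and fix $x\in E$. Let $m$ be the largest multiple of $n$ not exceeding $\min_{y\in E\setminus\{x\}}\nu(x,y)$. Choose $u\in\mathcal A^m$ with $x\in X_u$. All words of length $m$ meeting $E$ lie within distance $3$ of $u$ in $G_m$. By Lemma 2.3(b) and quasisymmetry, $\mu(E)\le Cr(u)^p$. By (2.1) and the choice of $m$, we also have $r(u)\le C\operatorname{diam}\phi(E)$. The mass distribution principle shows that $\phi(X)$ has Hausdorff dimension at least $p$. Hence $\dim_CJ\ge Q(t)$. $\square$

## 4. Continuity of the critical exponent

### 4.1. Upper semicontinuity

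**Proposition 4.1.** *The function $Q$ is upper semicontinuous on $(0,t_*]$.*

*Proof.* Let $p>Q(t_0)$, and choose $m\ge3$ with $b^pM_p(m)<1$ at $t_0$. The non-escaping set $X$ varies upper semicontinuously with $t$, and the maps $h_w$ vary continuously. So tiles of level $m$ that are disjoint at $t_0$ remain disjoint for $t$ near $t_0$. By Lemma 2.1(a), the words meeting $\Lambda$ or $i\Lambda$ do not depend on $t$. Thus $b^pM_p(m)<1$ for $t$ near $t_0$, and Lemma 3.2 gives $Q(t)\le p$. $\square$

### 4.2. Wide sets

Fix $1<p<2$ and put $q=p/(p-1)>2$. For a random set $Z\subset\mathcal A^n$, define
$$\|Z\|=\Big(\sum_w\mathbb P(w\in Z)^q\Big)^{1/q}.$$
Note that $\|Z\cup Z'\|\le\|Z\|+\|Z'\|$. The minimax theorem and Hölder duality give the standard formulas
$$E(n):=M_p(n)^{-1/p}=\min_Z\|Z\|,\qquad K_p(m)^{-1/p}=\min_P\Big(\sum_e\ell(e)\,\mathbb P(e\in P)^q\Big)^{1/q}.\tag{4.1}$$
The minima are taken over random spanning sets and random open paths, and the second formula requires $K_p(m)>0$. Put $E^*(n)=\max_{j\le n}E(j)$, so that $E^*(n)\ge E(0)=1$.

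Suppose that $t<t_*$ and that $k$ is large enough to ensure
$$\Lambda_\sigma^k\subset i(2t,\infty),\qquad\Lambda_\kappa^k\subset i(0,2t).\tag{4.2}$$
A connected set of words is a *barrier* if it meets every spanning continuum in $X$. It is *wide* if it is a barrier and meets all four corners of depth $k$. The next lemma says that wide sets cost no more than spanning sets, up to a constant. This takes the place of a rotational symmetry.

**Lemma 4.2.** *Assume (4.2). For every $n$ there is a random wide set $W_n\subset\mathcal A^n$ with $\|W_n\|\le C_1E^*(n)$, where $C_1$ depends only on $k$ and $p$.*

*Proof.* For $n\le k$, take $W_n=\mathcal A^n$. The group $\mathcal A$ acts on words through the first letter. We write $a(Z)$ for this action, so that $X_{a(Z)}=a(X_Z)$.

*Step 1: reaching the corners.* Let $n\ge k$. Take an optimal random spanning subset of $\mathcal A^{n-k+1}$, and delete the first letter to obtain $Z_0$. A spanning continuum meets the diagonal $\arg z=\pi/4$, which $F$ maps into $I(\sigma)$. Hence $Z_0$ is spanning and meets $I(\sigma)$. The set $Z_1=Z_0\cup\sigma(Z_0)$ is connected, because $Z_0$ itself meets the diagonal. It meets both $y$ and $iy$ for some $y\in\Lambda$ with $y\ge2t$.

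If a connected set $Z$ has this last property for $y$, then $\{1,\sigma\}Z$ is connected and has it for $h(y)\ge y$. Therefore $S_n=\{1,\sigma\}^kZ_1$ is connected and meets $\Lambda_1^k$ and $\Lambda_\sigma^k$. Its image $\tau(S_n)$ meets the other two corners. Moreover,
$$\|S_n\|\le 8\cdot2^{k/q}E^*(n).$$

*Step 2: constructing barriers.* Start with $R_k=\mathcal A^k$. Given a random barrier $R_n$, choose $\mathcal B=\{1,\tau\}$ or $\mathcal B=\{\sigma,\kappa\}$ by an independent fair coin, and put
$$R_{n+1}=\mathcal B\,\big(R_n\cup\tau(S_n)\big).$$
The set $R_n\cup\tau(S_n)$ is connected, since $R_n$ is a barrier. It meets $\Lambda_\kappa^k\subset I(\tau)$, so its two copies meet. Thus $R_{n+1}$ is connected.

The diagonal cuts $\Omega$ into two halves, and $\mathcal B$ corresponds to one of them. Any spanning continuum has a subcontinuum in this half joining the axis to the diagonal. The image of the subcontinuum under $F$ is spanning, so it meets $X_{R_n}$. Hence the subcontinuum meets $X_{R_{n+1}}$, and $R_{n+1}$ is a barrier.

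Each of the four first letters is used with probability $1/2$. Therefore
$$\|R_{n+1}\|\le\theta\,\big(\|R_n\|+\|S_n\|\big),\qquad\theta=\tfrac12\,4^{1/q}.$$
Since $q>2$, we have $\theta<1$. Summing a geometric series gives $\|R_n\|\le C(k,p)E^*(n)$. Finally, take $W_n=R_n\cup S_n\cup\tau(S_n)$. $\square$

### 4.3. Lower semicontinuity

**Proposition 4.3.** *The function $Q$ is lower semicontinuous on $(0,t_*)$.*

*Proof.* Let $1<p<Q(t_0)$. Then $p<2$. Fix $k$ such that (4.2) holds for all $t$ near $t_0$. Let $m$ be a large integer, to be chosen below.

All open edges, resistances $\ell(e)$ and values $K_p(m)$ in this proof refer to $t_0$. Let $P$ be an optimal random open path in (4.1), and let $L$ be the largest resistance in $G_m$. Condition (3.2) consists of strict inequalities for the endpoints of a cylinder. So for all $t$ near $t_0$ and every open edge $e=\{w,w'\}$, we still have $h_w=h_{w'}$ on a corner $\Lambda_c^{\ell(e)}$. We fix such a $t$ and construct random spanning sets for it.

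Let $n\ge m+L+2$. Choose the wide sets $W_j$ of Lemma 4.2 independently of $P$. For a word $u$ with $m\le|u|<n$, put
$$V(u)=uW_{n-|u|}\ \cup\ \bigcup_{a\in\mathcal A}uaW_{n-|u|-1}\ \subset\mathcal A^n.$$
By (4.2), the union of the four sets $aW_{j-1}$ is connected. It is also spanning, so it meets the barrier $W_j$. Hence $V(u)$ is connected. Its words begin with $u$, and
$$\|V(u)\|\le5C_1E^*(n-m).\tag{4.3}$$

Call two words *linked* if one is obtained from the other by appending a letter, or if they have the same length and their maps agree on a corner of depth $k$. If $u,u'$ are linked, then $V(u)\cup V(u')$ is connected. In the first case the two sets overlap. In the second, they contain copies of the same wide set, glued along a corner that it meets.

Let $e=\{w,w'\}$ be open, and let $\ell=\ell(e)$ and $c$ be as above. Put $u_j=wc1^j$ and
$$\mathcal T(e,w)=\{w,\,u_0,\,u_{\ell-1}\}\cup\{u_j\tau,\ u_j\tau\kappa,\ u_{j+1}\kappa:\ 0\le j\le\ell-2\}.$$
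This family is connected by links:

- $w$ is linked to $u_0$, the word $u_0$ to $u_0\tau$, and $u_j\tau$ to $u_j\tau\kappa$;
- $u_j\tau\kappa$ is linked to $u_{j+1}\kappa=u_j1\kappa$, because $h_\kappa(\Lambda_1^k)\subset\Lambda_\kappa^k\subset I(\tau)$;
- $u_{j+1}\kappa$ is linked to $u_{j+1}\tau$, because $\Lambda_\sigma^k\subset I(\sigma)$;
- $u_{\ell-1}\kappa$ is linked to $u_{\ell-1}$.

The family has at most $3\ell$ members, and any word has at most five prefixes in it. Define $\mathcal T(e,w')$ in the same way. The words $wc1^{\ell-1}$ and $w'c1^{\ell-1}$ are linked, since their maps agree on $\Lambda$. So $\mathcal T(e)=\mathcal T(e,w)\cup\mathcal T(e,w')$ is connected by links and contains $w$ and $w'$.

It follows that
$$Z=\bigcup_{e\in P}\ \bigcup_{u\in\mathcal T(e)}V(u)$$
is connected. It is spanning by Lemma 2.1(a), applied to the two ends of $P$. By independence, for each $z\in\mathcal A^n$,
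$$\mathbb P(z\in Z)\le\sum_e\sum_{u\in\mathcal T(e)}\mathbb P(e\in P)\,\mathbb P(z\in V(u)).$$
The valence of $G_m$ is at most six, so at most thirty terms on the right are nonzero. Hölder's inequality and (4.3) give
$$\|Z\|^q\le30^{q-1}\sum_e6\,\ell(e)\,\mathbb P(e\in P)^q\,\big(5C_1E^*(n-m)\big)^q.$$
Therefore, at the parameter $t$,
$$E(n)\le C_2\,K_p(m)^{-1/p}\,E^*(n-m),$$
where $C_2$ depends only on $k$ and $p$.

By Proposition 3.4, we may choose $m$ at the outset so that $C_2K_p(m)^{-1/p}\le1$. Then $E(n)$ is bounded by induction on $n$. So $M_p(n)$ does not tend to zero, and (3.1) gives $Q(t)\ge p$ for all $t$ near $t_0$. $\square$

## 5. The range of the conformal dimension

### 5.1. The two ends of the interval

**Lemma 5.1.** *We have $Q(t_*)=1$, and $Q(t)\to2$ as $t\to0$.*

*Proof.* At $t_*$ we have $v=i\beta$, so the two halves of $X$ have only the point $h(v)$ in common. There are no open paths, and $K_p(m)=0$. Proposition 3.4 forces $Q(t_*)=1$.

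As $t\to0$, we have $\beta\to\infty$ and $t\sim1/\beta$. For real $y$, the equation defining $h$ gives $h(y)^2\le1+y/t\le1+\beta y$. By induction, $h^k(1/\beta)=o(\beta)$ for each fixed $k$. Hence
$$2t<1/h^k(1/\beta)=\max\Lambda_\tau^k\quad\text{for all small }t.\tag{5.1}$$

Fix $k\ge3$ and such a $t$. Let $w=a_1\cdots a_n$ be a real word in which every $(k-1)$-st letter is $\tau$. Put
$$Z_w=\{a_1,\sigma\circ a_1\}\cdots\{a_n,\sigma\circ a_n\}.$$
If $w'$ is a nonempty suffix of $w$, the point $h_{w'}(1/\beta)$ has itinerary $w'\tau11\cdots$. This does not begin with $\tau1^{k-1}$. So the point lies above $\Lambda_\tau^k$, and $Z_{w'}$ meets $I(\sigma)$ at $ih_{w'}(1/\beta)$. By induction on the length of the suffix, $Z_w$ is connected and spanning.

The sets $Z_w$ approximate quarters of the circles in a Cantor set of circles. They are pairwise disjoint, each has $2^n$ elements, and there are at least $2^{n(1-1/(k-1))}$ of them. Hölder's inequality gives
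$$M_p(n)\ge2^{n(1-1/(k-1))}\,2^{n(1-p)}.$$
Thus $Q(t)\ge2-1/(k-1)$. $\square$

### 5.2. Escaping parameters

The free critical points escape exactly when $2t$ lies in a gap of $\Lambda$. We label the gaps and the endpoints of cylinders by their itineraries, so that they depend on $t$.

**Lemma 5.2.** *For each gap of $\Lambda$, the parameters for which $2t$ lies in this gap form a nonempty open interval. The two ends of the interval lie in $(0,t_*)$, and they are the only parameters for which $2t$ is an endpoint of the gap. The function $Q$ is constant on each such interval, and the union of these intervals is dense.*

*Proof.* In the coordinate $y=\log x$, the map $F$ on the real axis is $y\mapsto\log t+\log|2\sinh2y|$. On $\Lambda$, its derivative has modulus at least $A=2\coth(2\log\beta)>2$.

Let a dot denote differentiation with respect to $\log t$. At the fixed point $\beta$ we have $|\dot y|\le1/(A-1)$. If $y$ is a preimage of $y'$, then $|\dot y|\le(1+|\dot y'|)/A$. So every endpoint $x(t)$ of a cylinder satisfies
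$$\left|\frac{d\log x}{d\log t}\right|\le\frac1{A-1}<1.\tag{5.2}$$
In particular, $2t/x(t)$ is strictly increasing. The point $2t$ lies below a given gap for small $t$, by (5.1), and above it at $t_*$. This proves the first two assertions.

By Lemma 2.1, the graphs $G_n$ do not change while $2t$ stays in one gap. So $Q$ is constant on each interval.

Suppose that $2t\in\Lambda$ on a whole interval of parameters. Then $2t$ crosses no gap, so its itinerary is constant. It is therefore a pointwise limit of endpoints $x(t)$ of cylinders, which contradicts (5.2). $\square$

### 5.3. Sierpiński carpets

For escaping parameters, carpets in this family were found in [BDLSS05]. We need the non-escaping parameters as well.

**Lemma 5.3.** *If $t<t_*$ and $2t$ is not an endpoint of a gap of $\Lambda$, then $J$ is a Sierpiński carpet.*

*Proof.* By Lemma 2.2, $J$ is connected, locally connected and nowhere dense, and every Fatou component is an iterated preimage of the immediate basin $B$ of $\infty$.

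The domain $B$ is simply connected and symmetric in the imaginary axis, so it meets this axis in a connected set. Hence it avoids $i[-\beta,\beta]$. Since $f$ maps the unit circle into this segment, $B\subset\{|z|>1\}$. A point of $\partial B\cap\Lambda$ thus has its whole $F$-orbit in $h(\Lambda)$, and so equals $\beta$. By symmetry, $\partial B$ meets the axes only at $\pm\beta$ and $\pm i\beta$. The postcritical set lies on the axes, so our hypothesis shows that it avoids $\partial B$.

On $B$, the map $f$ is conjugate to $z\mapsto z^2$. All rays of $B$ land, and those with angles in $[j/4,(j+1)/4]$ lie in one closed quadrant. The angles of the rays landing at $\beta$ form a subset of $[-1/4,1/4]$ invariant under doubling. So only the ray of angle $0$ lands at $\beta$.

Suppose that two distinct rays land together. Their images remain distinct, since $\partial B$ contains no critical point. Eventually their angles are more than $1/4$ apart, and then their landing point lies on an axis. Iterating further gives two distinct rays landing at $\beta$, a contradiction. Hence $\partial B$ is a Jordan curve.

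This curve contains no critical value of any iterate $f^n$. Therefore the components of $f^{-n}(B)$ have disjoint closures and are bounded by Jordan curves. They are simply connected, because $J$ is connected. Any two Fatou components are components of $f^{-n}(B)$ for some $n$, which completes the proof. $\square$

*Proof of Theorem 1.1.* By Theorem 3.6, both conformal dimensions of $J_\lambda$ equal $Q(t)$, where $\lambda=-t^4$. Continuity on $(0,t_*)$ follows from Propositions 4.1 and 4.3. At $t_*$ it follows from Proposition 4.1, since $Q\ge1=Q(t_*)$. Parts (b) and (c) are Lemmas 5.1 and 5.2. $\square$

*Proof of Theorem 1.2.* Given $s\in(1,2)$, Theorem 1.1 provides $t\in(0,t_*)$ with $Q(t)=s$. If $2t$ is an endpoint of a gap, then $t$ is an end of one of the intervals in Lemma 5.2. By continuity, $Q=s$ on that interval, and we replace $t$ by one of its points. Lemma 5.3 now shows that $J$ is a Sierpiński carpet. $\square$

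*Proof of Corollary 1.3.* A subset of the sphere has conformal dimension at most $2$, and values in $(0,1)$ are excluded by [Kov06]. Theorems 1.1 and 1.2 realize $[1,2)$ in degree four. A Lattès map of degree four has the whole sphere as its Julia set and realizes $2$. Finally, for large $|c|$ the polynomial $z^4+c$ is hyperbolic with a Cantor Julia set. This set is quasisymmetric to the middle third Cantor set [DS97, Proposition 15.11], whose conformal dimension is $0$. $\square$
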